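\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\MM}{{\mathcal M}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\Real{\mathop{\rm Re}\nolimits}
\def\Ext{\mathop{\rm Ext}\nolimits}
\def\Area{\mathop{\rm Area}\nolimits}
\def\Out{\mathop{\rm Out}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\begin{frontmatter}

\title{Recurrence for the mapping class group on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the Hopf decomposition for the mapping class group of a closed surface acting on the character variety of a complex semisimple group: up to a null set, a representation is wandering exactly when its energy is a proper function on Teichm\"uller space. The proof rests on Hitchin's averaging of isomonodromy over the circle action on Higgs bundles, which makes the volume of a sublevel set of the energy independent of the complex structure. For $PSL(2,\C)$ we deduce that there is a largest domain of discontinuity, describe it by the lengths of simple closed curves, and show that the action is conservative on its complement. This complement contains the whole component of representations which do not lift to $SL(2,\C)$.
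\end{abstract}

\end{frontmatter}

\section{Introduction}

The mapping class group $\Gamma$ of a closed oriented surface $\Sigma$ of genus $g\ge 2$ acts on the character variety $\MM$ of representations of $\pi_1(\Sigma)$ in a Lie group $G$, preserving Goldman's symplectic volume. Two opposite kinds of behaviour are well understood. For compact $G$ the action is ergodic on each component \cite{Gold97},\cite{PX}. On Teichm\"uller space $\TT$, and on the quasi-Fuchsian representations in $PSL(2,\C)$, it is properly discontinuous. The character variety of a complex group contains representations of both kinds. It is a long-standing problem, set out by Goldman in \cite{Gold06} and surveyed in \cite{Can}, to say where one behaviour gives way to the other. We solve here the part of this problem which concerns recurrence.

The method comes from Hitchin's construction \cite{Hit26} of the universal Higgs bundle moduli space. Let $E(t,x)$ be the energy of the harmonic map attached to $t\in\TT$ and $x\in\MM$. Its derivative in $t$ is the real part of a quadratic function of the Higgs field, and so has mean zero under $\Phi\mapsto e^{i\theta}\Phi$. Hitchin uses this to turn isomonodromy into a Hamiltonian connection which preserves the energy. We use the consequence that
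$$V(R)=\vol\{x\in\MM: E(t,x)\le R\}$$
does not depend on $t$, however close the curve is to being singular. The region $E\le R$ in $(\TT\times\MM)/\Gamma$ therefore has finite volume, and we compute this volume a second time by integrating first over $\TT$. The result, Theorem \ref{hopf}, holds for every complex semisimple $G$. The representations $x$ for which $E(\cdot,x)$ is proper form the dissipative part of the action, and almost every other representation returns infinitely often to each of its neighbourhoods.

The main application is to $G=PSL(2,\C)$. Write $\ell_x(c)$ for the translation length in $\HH^3$ of a simple closed curve $c$ under $x$, and $\ell_0(c)$ for its length in a fixed hyperbolic metric on $\Sigma$. Put
\begin{equation}\label{defD}
\DD=\Big\{x\in\MM:\ \inf_c\frac{\ell_x(c)}{\ell_0(c)}>0\Big\},
\end{equation}
where $c$ runs over the essential simple closed curves. We prove in Theorem \ref{domain} that $\DD$ is open, that $\Gamma$ acts on it properly discontinuously, that it contains every other open set with this property, and that the action on its complement is conservative. This is the closed surface counterpart of Minsky's conjecture \cite{Min13} that the primitive-stable representations form the domain of discontinuity of $\Out(F_n)$. In Theorem \ref{nonlift} we show that every point of $\DD$ lifts to $SL(2,\C)$. One of the two components of $\MM$ thus has no domain of discontinuity, and no wandering set of positive measure. We also find that quasi-Fuchsian space has finite volume modulo $\Gamma$, and an explicit version of the argument gives Minsky's conjecture for $n=2$.

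Goldman and Wentworth \cite{GW}, and Labourie \cite{Lab}, used properness of the energy to obtain proper actions, and Theorem \ref{hopf} is a measurable converse. The closest results I know for $PSL(2,\C)$ are those of Souto and Storm \cite{SS} and M.~Lee \cite{Lee}, which show that the action is not proper near the boundary of quasi-Fuchsian space. Conditions on simple curves like (\ref{defD}) go back to Bowditch \cite{Bow} and have been studied for closed surfaces by Tholozan and Wang \cite{TW}. For $PSL(2,\R)$ see \cite{MW} and the recent paper \cite{Wan}. Goldman's full conjecture says that $\DD$ is quasi-Fuchsian space and that the action elsewhere is ergodic on each component. We prove neither of these two further statements.

\section{The energy}
\subsection{Basic properties}\label{basic}

Let $G$ be a connected complex semisimple Lie group and let $\MM=\Hom(\pi_1(\Sigma),G)/\!/G$. We write $\tr$ for a fixed positive multiple of the Killing form, which for $PSL(2,\C)$ is to be the ordinary trace form. Let $\MM^{irr}$ be the open set of representations whose image lies in no proper parabolic subgroup. Let $\MM^\circ\subset\MM^{irr}$ be the complex manifold of those whose centralizer is the centre of $G$, and $n$ its dimension.

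Given $t\in\TT$, the theorems of Donaldson \cite{Don} and Corlette \cite{Cor} put the flat connection of $x\in\MM$ in the form $\nabla_A+\Phi+\Phi^*$. Here $A$ is unitary, $\Phi$ is holomorphic and $F_A+[\Phi,\Phi^*]=0$. In a local coordinate we write $\Phi=\phi\,dz$, $|\phi|^2=\tr\phi\phi^*$, and $d^2z$ for the Euclidean area element. Define
$$E(t,x)=i\int_\Sigma\tr\Phi\wedge\Phi^*=2\int_\Sigma|\phi|^2\,d^2z.$$
This is $-f$ in the notation of \cite{Hit26}. It is a fixed multiple of the least Dirichlet energy of an equivariant map from the universal cover of $\Sigma$ to the symmetric space of $G$, and $E(\gamma t,\gamma x)=E(t,x)$ for $\gamma\in\Gamma$. We use the following facts from \cite{Hit87},\cite{Simp},\cite{CTW}.
\begin{itemize}
\item
For fixed $t$ the function $E(t,\cdot)$ is continuous and proper on $\MM$. On the orbifold $\TT\times\MM^{irr}$ the function $E$ is smooth.
\item
Each $t$ defines a hyperk\"ahler metric on $\MM^\circ$, with K\"ahler forms $\omega_1,\omega_2,\omega_3$. The form $\omega_1$ is the real part of the Goldman form, so it is independent of $t$ and invariant under $\Gamma$. The form $\omega_2$ belongs to the complex structure of the character variety, and $\omega_2=dd^cE(t,\cdot)$.
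\item
For each $t$ the circle action $\Phi\mapsto e^{i\theta}\Phi$ on $\MM^\circ$ preserves $\omega_1$ and $E(t,\cdot)$.
\end{itemize}
Our measure is $\nu=\omega_1^n/n!=\omega_2^n/n!$ on $\MM^\circ$, extended by zero to $\MM$.

\subsection{Variation of the energy}

Fix $x\in\MM^{irr}$ and deform $t$ by a Beltrami differential $\mu$. The first variation is \cite[\S2.2]{Hit26}
\begin{equation}\label{var}
\dot E=-4\Real\int_\Sigma\tr\phi^2\,\mu\;d^2z.
\end{equation}
Our normalization is that the stretch $\Real z+i\,{\rm Im}\,z\mapsto e^s\Real z+ie^{-s}\,{\rm Im}\,z$ has $\mu=1$ at $s=0$. The quotient norm defined by $\Vert\mu\Vert_\infty$ is then the Teichm\"uller metric, whose distance we denote by $d$. Since $|\tr\phi^2|\le|\phi|^2$ we have $|\dot E|\le 2\Vert\mu\Vert_\infty E$, and hence
\begin{equation}\label{lip}
E(t',x)\le e^{2d(t,t')}E(t,x).
\end{equation}

\subsection{Volume}

Hitchin's connection is the mean of the flat connections obtained by rotating isomonodromy through the circle. Its parallel transport preserves both $\omega_1$ and $E$, and on a smooth moduli space this gives the next proposition at once. Since $\MM$ is singular, we carry out the averaging under an integral sign instead.

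\begin{proposition}\label{volume}
The volume $V(R)=\nu\{x:E(t,x)\le R\}$ is finite and independent of $t\in\TT$.
\end{proposition}

\begin{proof}
Fix $t$ and take a resolution of the closure of $\MM^\circ$ which is an isomorphism over $\MM^\circ$. The pull-back of $E(t,\cdot)$ is continuous and proper. It is plurisubharmonic outside a proper analytic subset, hence everywhere. The Monge--Amp\`ere measure of a locally bounded plurisubharmonic function is finite on compact sets \cite{BT}, and on $\MM^\circ$ this measure is $\omega_2^n$. So the volume is finite.

Now let $\chi$ be a smooth compactly supported function on $\R$ and put $W(t)=\int\chi(E(t,x))\,d\nu(x)$. By (\ref{lip}), as $t$ ranges over a compact set the integrands are supported in one set of finite volume and have bounded derivatives in $t$. Therefore
$$\dot W=\int\chi'(E)\,\dot E\,d\nu.$$
The quarter turn $\Phi\mapsto i\Phi$ preserves $\nu$ and $E$, and by (\ref{var}) it changes the sign of $\dot E$. So $\dot W=0$ and $W$ is constant. Finally let $\chi$ decrease to the characteristic function of $[0,R]$.
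\end{proof}

\section{The Hopf decomposition}

Call a Borel set $A\subset\MM$ {\it wandering} if $\nu(\gamma A\cap A)>0$ for only finitely many $\gamma\in\Gamma$. If there are $k$ such elements then
\begin{equation}\label{mult}
\sum_{\gamma\in\Gamma}1_A(\gamma x)\le k\qquad\mbox{for almost all }x.
\end{equation}
The action is {\it dissipative} on an invariant set which is a countable union of wandering sets. It is {\it conservative} on an invariant set which has no wandering subset of positive measure. In the second case, almost every point of any Borel subset $A$ returns to $A$ under infinitely many elements of $\Gamma$. Indeed, the points of $A$ with a given finite set of returning elements form a wandering set.

We need a measure on $\TT$. McMullen \cite[Theorem 1.1]{McM} constructs a $\Gamma$-invariant Riemannian metric which is bi-Lipschitz to the Teichm\"uller metric, has bounded curvature, has injectivity radius bounded below on $\TT$, and gives $\TT/\Gamma$ finite volume. Let $m$ be its volume measure. Then there is a Borel set $F\subset\TT$ with $m(F)<\infty$ whose translates cover $\TT$. There is also a constant $v>0$ such that every Teichm\"uller ball of radius $1$ has measure at least $v$.

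\begin{lemma}\label{unfold}
If a Borel set $A$ satisfies {\rm(\ref{mult})} then
$$\int_A m\{t\in\TT:E(t,x)\le R\}\,d\nu(x)\le k\,m(F)\,V(R).$$
\end{lemma}

\begin{proof}
By Fubini's theorem and the invariance of $m$, the left hand side is at most
$$\sum_{\gamma\in\Gamma}\int_F\nu\{x\in A:E(\gamma t,x)\le R\}\,dm(t).$$
By the invariance of $\nu$ and $E$ this equals
$$\int_F\sum_{\gamma\in\Gamma}\nu\big(\gamma^{-1}A\cap\{E(t,\cdot)\le R\}\big)\,dm(t).$$
The integrand is at most $kV(R)$ for every $t$, by (\ref{mult}) and Proposition \ref{volume}.
\end{proof}

Let $P$ be the set of $x\in\MM^\circ$ for which $E(\cdot,x)$ is a proper function on $\TT$. It is invariant. It is also a Borel set, because properness can be tested on a countable dense subset of $\TT$.

\begin{theorem}\label{hopf}
For every connected complex semisimple group $G$, the action of $\Gamma$ is dissipative on $P$ and conservative on $\MM\setminus P$.
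\end{theorem}

\begin{proof}
Fix $t_0\in\TT$. For $x\in P$ the set
$$\Lambda_R(x)=\{\gamma:E(t_0,\gamma x)\le R\}=\{\gamma:E(\gamma^{-1}t_0,x)\le R\}$$
is finite, since $\Gamma$ acts properly on $\TT$. For an integer $R$ and a finite set $\Lambda\subset\Gamma$, consider the set of $x\in P$ with $E(t_0,x)\le R$ and $\Lambda_R(x)=\Lambda$. If it contains both $x$ and $\gamma x$ then $\gamma\in\Lambda$, so it is wandering. These countably many sets cover $P$.

Now let $A$ be any wandering set. By Lemma \ref{unfold}, for almost every $x\in A$ all the sublevel sets of $E(\cdot,x)$ have finite measure. Take such an $x$ in $\MM^\circ$, and suppose that $\{E(\cdot,x)\le R\}$ is not compact. It is closed and the Teichm\"uller metric is complete, so it contains infinitely many points at mutual distances greater than $2$. The unit balls about these points are disjoint and each has measure at least $v$. By (\ref{lip}) they all lie in $\{E(\cdot,x)\le e^2R\}$, which is a contradiction. So almost every point of $A$ lies in $P$.
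\end{proof}

\begin{remark}
If the energy is bounded along a divergent sequence in $\TT$ which stays in the thick part, then the orbit of $x$ returns infinitely often to a compact set, and recurrence is no surprise. The difficulty lies with sequences which go deeper and deeper into the thin part. This is where it matters that $V(R)$ is the same for all $t$.
\end{remark}

\begin{remark}
The model for the theorem is Sullivan's identification of the conservative part of a Kleinian group with its horospherical limit set \cite{Sul81},\cite{Kai}. The sublevel sets of $E(\cdot,x)$ play the role of horoballs. The unfolding in Lemma \ref{unfold} is of the kind used by Mirzakhani \cite{Mir} to integrate over moduli space.
\end{remark}

\section{Applications to $PSL(2,\C)$}

In this section $G=PSL(2,\C)$. If $u$ is the equivariant harmonic map to $\HH^3$ with curvature $-1$, then $E=\frac14\int_\Sigma|du|^2$. The variety $\MM$ has two irreducible components $\MM^+$ and $\MM^-$, which are disjoint and consist respectively of the representations which do and do not lift to $SL(2,\C)$. The set $\MM^\circ$ is dense in each of them \cite{Gold88},\cite{Li}. We put $a=\pi(2g-2)$, which is the least energy of a Fuchsian representation.

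\subsection{Descent of the energy}

In rank one the gradient of a large energy is almost as big as (\ref{lip}) allows. Estimates of this kind are due to Wolf \cite{Wolf} and Minsky \cite{Min92}. Here is a proof from the Higgs bundle equations.

\begin{lemma}\label{grad}
For all $t$ and $x$ we have $E-2\int_\Sigma|\tr\phi^2|\,d^2z\le a$.
\end{lemma}

\begin{proof}
We may assume that $\Phi\ne0$. Since $\phi$ is holomorphic and $F_A=-[\phi,\phi^*]\,dz\wedge d\bar z$, away from the zeros of $\phi$ we have
$$\partial_z\partial_{\bar z}\log|\phi|^2\ \ge\ \frac{\tr\big([[\phi,\phi^*],\phi]\,\phi^*\big)}{|\phi|^2}=\frac{|[\phi,\phi^*]|^2}{|\phi|^2}.$$
By Gauss--Bonnet for the metric $|\phi|^2|dz|^2$, the left hand side has integral $\pi(2g-2-N)\le a$, where $N$ is the number of zeros of $\Phi$. Putting a trace-free $2\times2$ matrix in triangular form shows that
$$|[\phi,\phi^*]|^2=2\big(|\phi|^4-|\tr\phi^2|^2\big).$$
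So the right hand side is at least $2(|\phi|^2-|\tr\phi^2|)$, and we integrate.
\end{proof}

For $x\in\MM^{irr}$ let $S_x=\{t\in\TT:E(t,x)\le3a\}$.

\begin{proposition}\label{descent}
The set $S_x$ is path-connected and contains points where $E<3a$. For $t\notin S_x$ we have $E(t,x)\ge a\,e^{2d(t,S_x)}$.
\end{proposition}

\begin{proof}
We claim that at every point of $\TT$ there is a tangent vector $Y$ with
\begin{equation}\label{pseudo}
\Vert Y\Vert<1,\qquad dE(Y)<-2(E-2a).
\end{equation}
Where $E\le a$ take $Y=0$. Where $E>a$, Lemma \ref{grad} shows that $q=\tr\Phi^2$ is not zero. By (\ref{var}) and the same lemma, $\mu=\bar q/|q|$ gives $\dot E\le-2(E-a)$, and we take a slightly shorter multiple of this vector.

The conditions (\ref{pseudo}) are open and convex in $Y$, so a partition of unity gives a smooth vector field which satisfies them everywhere. It is bounded for a complete metric, so it has a flow $\psi_s$. For $s\ge0$,
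$$d(t,\psi_st)\le s,\qquad E(\psi_st,x)-2a\le e^{-2s}\big(E(t,x)-2a\big).$$
Hence the flow maps $S_x$ into itself, and carries any compact set into $\{E<3a\}$ in finite time. Given two points of $S_x$, join them by a path in $\TT$ and let the path flow into $S_x$. Together with the trajectories of the end points this connects them within $S_x$. Finally, a point $t\notin S_x$ reaches $S_x$ by the time $s=\frac12\log(E(t,x)/a)$.
\end{proof}

The connectedness of $S_x$ is the analogue of Bowditch's theorem \cite{Bow} that the curves of small trace on a punctured torus form a connected subgraph of the Farey graph.

\subsection{Simple closed curves}

Fix $t_0\in\TT$. Let $\Ext_t(c)$ be the extremal length of $c$, the reciprocal of the supremum of the moduli of embedded annuli with core $c$. We use two results of Kerckhoff \cite{Ker}. The first is the formula
$$e^{2d(t_0,t)}=\sup_c\frac{\Ext_{t_0}(c)}{\Ext_t(c)}.$$
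The second is that extremal length extends continuously to measured foliations, so that $\Ext_{t_0}(c)/\ell_0(c)^2$ is bounded above and below by positive constants.

\begin{lemma}\label{length}
For every $x\in\MM$,
$$\inf_{t\in\TT}\ e^{-2d(t_0,t)}E(t,x)=\frac14\inf_c\frac{\ell_x(c)^2}{\Ext_{t_0}(c)}.$$
\end{lemma}

\begin{proof}
In an annulus of modulus $M$ with core $c$, each core circle has image of length at least $\ell_x(c)$. So $\int|du|^2\ge M\ell_x(c)^2$, and $4E(t,x)\ge\ell_x(c)^2/\Ext_t(c)$ for all $c$. With Kerckhoff's formula this shows that the left hand side is at least the right.

Conversely, let $\epsilon$ denote the left hand side. Fix $c$, an annulus in $(\Sigma,t_0)$ with core $c$, and a number $L>\ell_x(c)$. As $\HH^3$ is contractible, there is an equivariant Lipschitz map which runs around the middle circle of the annulus at constant speed with length at most $L$. Cut along this circle and insert a flat cylinder of modulus $M$, extending the map so that it is constant along the generators. This gives a point $t_M$ with $\Ext_{t_M}(c)\le1/M$. Hence
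$$\epsilon\,M\Ext_{t_0}(c)\le\epsilon\,e^{2d(t_0,t_M)}\le E(t_M,x)\le C+\tfrac14L^2M,$$
where $C$ does not depend on $M$. Let $M\to\infty$ and then $L\to\ell_x(c)$.
\end{proof}

A reducible character gives length zero to every separating curve, so the set $\DD$ of (\ref{defD}) lies in $\MM^{irr}$.

\begin{proposition}\label{equiv}
For $x\in\MM^{irr}$ the following are equivalent: {\rm(i)} $x\in\DD$; {\rm(ii)} $E(\cdot,x)$ is proper; {\rm(iii)} $S_x$ is compact.
\end{proposition}

\begin{proof}
Lemma \ref{length} shows that (i) implies (ii), which clearly implies (iii). Assume (iii). Then $E(\cdot,x)$ is nowhere zero, for otherwise it would vanish identically by (\ref{lip}). So $e^{-2d(t_0,t)}E(t,x)$ has a positive lower bound on $S_x$. By Proposition \ref{descent} it has one outside $S_x$ as well, and Lemma \ref{length} gives (i).
\end{proof}

\subsection{The domain of discontinuity}

\begin{theorem}\label{domain}
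The set $\DD$ is open and $\Gamma$ acts on it properly discontinuously. The action on $\MM\setminus\DD$ is conservative. Every invariant open subset of $\MM$ on which $\Gamma$ acts properly discontinuously is contained in $\DD$.
\end{theorem}

\begin{proof}
Let $x\in\DD$. The set $K=\{E(\cdot,x)\le4a\}$ is compact, and contains a point $t_1$ with $E(t_1,x)<3a$. For all $y$ near $x$ we have $E(t_1,y)<3a$, and $E(\cdot,y)>3a$ on the boundary of $K$. Since $S_y$ is connected it lies in $K$. So $y\in\DD$, and $\DD$ is open. Moreover Proposition \ref{descent} gives $E(t,y)\ge a\,e^{2d(t,K)}$ for $t\notin K$. Thus $E(\cdot,y)$ is proper uniformly for $y$ in a compact set $Q\subset\DD$. If $y$ and $\gamma y$ both lie in $Q$ then $E(\gamma^{-1}t_0,y)=E(t_0,\gamma y)$ is bounded, and this leaves only finitely many possibilities for $\gamma$.

The second statement follows from Theorem \ref{hopf}, since $P=\DD\cap\MM^\circ$ by Proposition \ref{equiv}.

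For the third, let $\Gamma$ act properly discontinuously on an invariant open set $U$. We first show that every simple closed curve $c$ is loxodromic throughout $U$. Each element of $SL(2,\C)$ is a commutator, so in either component $\MM^\pm$ a representation can be prescribed arbitrarily on $g-1$ handles. These handles can be chosen to contain $c$. It follows that the squared trace of $c$ is a non-constant regular function on each of the irreducible varieties $\MM^\pm$, and is therefore an open map. If it took a value in $[0,4]$ on $U$, then at some point of $U$ the curve $c$ would be elliptic of finite order $r$. That point would be fixed by the $r$-th power of the Dehn twist about $c$, an element of infinite order. This is impossible. In particular $U\subset\MM^{irr}$.

Now take $x\in U$. The space of homomorphisms is smooth at an irreducible representation, so we can choose a coordinate ball $B$ in it which is centred at a representative of $x$ and maps into $U$. On $B$ each $\ell(c)$ is twice the logarithm of the modulus of the larger eigenvalue, so it is a positive pluriharmonic function. Let $B'$ be the concentric ball of half the radius. Harnack's inequality gives a constant $C$, independent of $c$, such that
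$$\ell_y(c)\le C\,\ell_x(c)\qquad\mbox{for all }y\in B'.$$
The image of $B'$ is open and relatively compact in $U$, so it is a wandering set of positive measure. By the second statement it contains a point $y\in\DD$. The last inequality then shows that $x\in\DD$.
\end{proof}

\begin{remark}
The passage from the absence of elliptic elements to a uniform comparison of lengths is familiar from Sullivan's work on stability \cite{Sul85}. Theorem \ref{hopf} supplies a point of $\DD$ with which to compare.
\end{remark}

\subsection{Representations which do not lift}

We need one result on minimal surfaces, due to Osserman \cite{Oss} in Euclidean space and to Gulliver \cite{Gul} in a Riemannian $3$-manifold. Suppose that a non-constant conformal harmonic map from a disc has least area among maps with the same boundary values. Then it has no true branch point in the interior. In other words, near any branch point it is a branched covering of an embedded surface.

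\begin{theorem}\label{nonlift}
The set $\DD$ does not meet $\MM^-$. Hence the action of $\Gamma$ on $\MM^-$ is conservative, and is properly discontinuous on no non-empty open subset.
\end{theorem}

\begin{proof}
Let $x\in\DD$ and let $Z\subset\TT$ be the set where $E(\cdot,x)$ takes its least value $E_0>0$. It is compact and non-empty. At $t\in Z$ equation (\ref{var}) gives $\tr\Phi^2=0$. So the harmonic map $u$ is a branched conformal minimal immersion, with $\Area(u)=2E_0$.

This map has least area among equivariant maps, as in \cite{SY},\cite{SU}. To see this, let $u'$ be a smooth equivariant map and $h_0$ a metric on $\Sigma$. Put $h_\delta=u'^*g_{\HH^3}+\delta h_0$. Computing the energy of $u'$ in the conformal class of $h_\delta$ gives $2E_0\le\Area(h_\delta)$, and the right hand side tends to $\Area(u')$ as $\delta\to0$.

Suppose that $u$ has a branch point $p$. By the theorem just quoted there is a holomorphic coordinate $z$ centred at $p$ in which $u=u_1(z^r)$, where $r\ge2$ and $u_1$ is a conformal embedding. For small $s\in\C$ put $w_s(z)=z^r+sz^{r-2}$. Fix a small $\eta>0$, remove the disc $|z^r|<\eta$ from the surface, and glue in the disc $|w_s|<\eta$ by identifying $w_s$ with $z^r$ near the boundary. This defines a holomorphic map $s\mapsto t(s)\in\TT$ with $t(0)=t$. Its derivative at $s=0$ is represented, up to sign, by the vector field $(rz)^{-1}\partial/\partial z$ on an annulus about $p$. It therefore pairs non-trivially with any holomorphic quadratic differential which does not vanish at $p$, and $t(s)$ is not constant. On the new surface, use $u_1\circ w_s$ in the new disc and $u$ elsewhere. This map is equivariant and conformal, and has the same area as $u$. Hence $t(s)\in Z$.

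Embed $\TT$ in $\C^{3g-3}$ by the Bers embedding, and choose $t\in Z$ at which the Euclidean norm is greatest. By the maximum principle no non-constant holomorphic disc in $Z$ is centred at $t$. For this $t$ the map $u$ is therefore an immersion. The obstruction to lifting $x$ to $SL(2,\C)$ is the class $w_2$ of the oriented rank $3$ bundle on $\Sigma$ defined by $u^*T\HH^3$. For an immersion this bundle is $T\Sigma\oplus\R$, and $w_2(T\Sigma)=0$. So $x\in\MM^+$. The remaining statements follow from Theorem \ref{domain}.
\end{proof}

\begin{remark}
The same parity forces a branch point on projective structures whose holonomy does not lift \cite{GKM}. For $PSL(2,\R)$, the use of harmonic maps to study the mapping class group action on a component with a given characteristic class is, as I recall, an unpublished idea of J.~Souto.
\end{remark}

\section{Examples}
\subsection{Quasi-Fuchsian space}

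The orbit map of a quasi-Fuchsian representation is a quasi-isometric embedding, so these representations lie in $\DD$. Let $A\subset\DD$ be a Borel set which meets each orbit once. Stabilizers are finite subgroups of $\Gamma$, so (\ref{mult}) holds with $k=84(g-1)$. For each $x\in A$ the set $S_x$ is non-empty, and by (\ref{lip}) we have $E(\cdot,x)\le3e^2a$ on a unit ball about any of its points. Lemma \ref{unfold} now gives
$$\nu(A)\le\frac{84(g-1)\,m(F)\,V(3e^2a)}{v}.$$
So $\DD/\Gamma$ has finite Goldman volume, and so does the quotient of quasi-Fuchsian space by the mapping class group.

\subsection{The punctured torus}

For the punctured torus the finiteness of the volume can be seen in coordinates. The $SL(2,\C)$ character variety of $F_2=\langle\alpha,\beta\rangle$ is $\C^3$, with coordinates $x,y,z$ the traces of $\alpha,\beta,\alpha\beta$. The group $\Out(F_2)$ preserves Lebesgue measure and the function
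$$\kappa=x^2+y^2+z^2-xyz-2.$$
Bowditch's set $\mathcal B$ consists of the characters for which no primitive class has trace in $[-2,2]$ and only finitely many have $|\tr|\le2$. It is open and the action on it is properly discontinuous \cite{Bow},\cite{TWZ}. It coincides with the set of primitive-stable characters \cite{LX},\cite{Ser}. At each point of $\mathcal B$ the translation length of a primitive class is therefore bounded below by a positive multiple of its cyclically reduced word length. Conversely, such a bound clearly implies the two conditions defining $\mathcal B$.

\begin{proposition}
The action of $\Out(F_2)$ on $\C^3\setminus\mathcal B$ is conservative, and $\mathcal B$ contains every invariant open set on which the action is properly discontinuous.
\end{proposition}

\begin{proof}
For $x\notin[-2,2]$ write $x=\lambda+\lambda^{-1}$ with $|\lambda|>1$, and put $y=\xi+\zeta$, $z=\lambda\xi+\lambda^{-1}\zeta$. The twist $T:\beta\mapsto\alpha\beta$ acts by $(\xi,\zeta)\mapsto(\lambda\xi,\lambda^{-1}\zeta)$. We have $\kappa-2=(x^2-4)(1-\xi\zeta)$ and
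$$dx\wedge dy\wedge dz=\pm\frac{dx}{\sqrt{x^2-4}}\wedge\frac{d\xi}{\xi}\wedge d\kappa.$$
Up to a null set, the region $|x|\le2$, $|\kappa|\le R$ has a fundamental domain $Q$ for $T$ defined by $1\le|\xi|<|\lambda|$. Its volume is
$$\vol(Q)=\pi R^2\int_{|x|\le2}\frac{2\pi\log|\lambda|}{|x^2-4|}\,d^2x<\infty.$$

Let $A$ be a wandering set on which $|\kappa|\le R$, with $k$ as in (\ref{mult}). The group is transitive on primitive classes. So at almost every point of $A$, the number of primitive classes with $|\tr|\le2$ is at most the number of elements which carry that point into $Q$. The integral of this number over $A$ is at most $k\vol(Q)$, and the number is finite almost everywhere. The characters for which some primitive class has trace in $[-2,2]$ form a null set. Hence almost every point of $A$ lies in $\mathcal B$.

Now let the action be properly discontinuous on $U$. As in Theorem \ref{domain}, no primitive class has trace in $[-2,2]$ on $U$, since otherwise a power of a twist would have a fixed point there. Every ball in $U$ meets $\mathcal B$ by the first part. Harnack's inequality transfers the lower bound for translation lengths from such a point to the centre of the ball.
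\end{proof}

\section{Further aspects}
\subsection{Families of curves and real forms}

The proof of Theorem \ref{hopf} uses little about $\TT$. Let $S=\HH^2/\Gamma_S$ be a hyperbolic Riemann surface of finite area which is the base of a holomorphic family of curves of genus $g$, for instance a finite cover of a Teichm\"uller curve. The classifying map $\HH^2\to\TT$ is Lipschitz by Royden's theorem \cite{Roy}, and all unit discs in $\HH^2$ have the same area. The same proof then shows that the dissipative part for $\Gamma_S$ consists, up to a null set, of the representations whose energy is proper on $\HH^2$.

For a real form of $G$, the circle acts on each component of the character variety and preserves $\omega_1$ \cite[\S7.1]{Hit26}. So the averaging in Proposition \ref{volume} goes through, and Theorem \ref{hopf} holds on any component where the sublevel sets of the energy have finite volume. This includes every smooth component.

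\subsection{What remains}

By Theorems \ref{domain} and \ref{nonlift}, quasi-Fuchsian space is the whole domain of discontinuity for $PSL(2,\C)$ if and only if every point of $\DD\subset\MM^+$ is quasi-Fuchsian. The proof of Theorem \ref{nonlift} shows that each such point has an equivariant least-area surface which is immersed, but it does not show that this surface is embedded. Conservativity is a necessary condition for the ergodicity which Goldman conjectures, and our argument gives no bound on the number of ergodic components.

In higher rank Lemma \ref{grad} fails, because there are minimal surfaces of arbitrarily large energy. We do not know in that case whether the set $P$ of Theorem \ref{hopf} agrees almost everywhere with an open set.

\end{document}
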